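\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{cor}{Corollary}
\theoremstyle{remark}
\newtheorem{rk}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\A}{\mathcal A}
\newcommand{\X}{\mathcal X}
\newcommand{\G}{\mathcal G}
\newcommand{\C}{\mathcal C}
\newcommand{\vv}{\boldsymbol v}
\newcommand{\one}{\mathbf 1}

\begin{document}

\title{Hooley's $\Delta_r$-functions on average}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the mean value of Hooley's function $\Delta_r(n)$ over $n\le x$ lies between constant multiples of $(\log\log x)^{r-0.647}$ and $(\log\log x)^{r-1/2}$, for every $r\ge2$. A bound by a power of $\log\log x$ was previously known only for $r=2$, by work of Koukoulopoulos and Tao. We also show that $\Delta_r(n)\le(\log\log n)^{1/2}$ for almost all $n$, whatever the value of $r$.
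\end{abstract}

\maketitle

\section{Introduction}

Fix an integer $r\ge2$ and consider all factorizations $n=d_1\cdots d_r$ of a positive integer $n$. How many of them can have factors of approximately the same sizes? This is measured by
$$\Delta_r(n)=\max_{u_1,\dots,u_{r-1}\in\R}\bigl|\{(d_1,\dots,d_{r-1}):d_1\cdots d_{r-1}\mid n,\ u_i<\log d_i\le u_i+1\ (1\le i<r)\}\bigr|.$$
Hooley \cite{H} introduced these functions and applied their mean values to Diophantine approximation and to Waring's problem. Hall and Tenenbaum \cite{HT2,HT} proved that
\begin{equation}\label{ht}
\sum_{n\le x}\Delta_r(n)\ll_r x\exp\bigl\{C_r\sqrt{\log\log x\,\log\log\log x}\bigr\}\qquad(x\ge16).
\end{equation}
For $r=2$ much more is now known. Koukoulopoulos and Tao \cite{KT} obtained the bound $x(\log\log x)^{11/4}$, and de la Bret\`eche and Tenenbaum \cite{BT2} lowered the exponent to $5/2$. In the opposite direction, Ford, Koukoulopoulos and Tao \cite{FKT} showed that
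\begin{equation}\label{fkt}
\sum_{n\le x}\Delta_2(n)\gg_\epsilon x(\log\log x)^{1+\eta-\epsilon}\qquad(x\ge16,\ \epsilon>0),
\end{equation}
where $\eta=0.3533\ldots$ is the constant of Ford, Green and Koukoulopoulos \cite{FGK}. For $r\ge3$, as far as we know, \eqref{ht} has not been improved, and it has remained open whether the mean value is bounded by a power of $\log\log x$. We prove that it is, and we locate the exponent in an interval of length less than $0.15$.

\begin{thm}\label{th1}
Let $r\ge2$ and $\epsilon>0$. For $x\ge16$ we have
$$x(\log\log x)^{r-1+\eta-\epsilon}\ll_{r,\epsilon}\sum_{n\le x}\Delta_r(n)\ll_r x(\log\log x)^{r-1/2}.$$
\end{thm}

We do not determine the exact exponent. The upper bound carries over to short intervals and to polynomial values.

\begin{cor}\label{cor1}
Let $r\ge2$ and $0<\alpha<1$, and let $F\in\Z[X]$ be irreducible and without fixed prime divisor. For large $x$ and $x^\alpha\le y\le x$ we have
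$$\sum_{x<n\le x+y}\Delta_r(|F(n)|)\ll_{r,F,\alpha}y(\log\log x)^{r-1/2}.$$
\end{cor}

\begin{proof}
Let $\rho(n)$ be the number of roots of $F$ modulo $n$, and let $\tau_r$ be the $r$-fold divisor function. Since $\Delta_r(mn)\le\tau_r(m)\Delta_r(n)$ for coprime $m$ and $n$, the theorem of Nair and Tenenbaum \cite[Theorem 1]{NT} shows that the sum is
$$\ll y\prod_{p\le x}\Bigl(1-\frac{\rho(p)}p\Bigr)\sum_{n\le x}\frac{\Delta_r(n)\rho(n)}n.$$
The product is $\ll1/\log x$ by the prime ideal theorem. The last sum is $\ll(\log x)(\log\log x)^{r-1/2}$ by Remark \ref{poly}, Lemma \ref{transfer} and Theorem \ref{th1}.
\end{proof}

{\bf The normal order.} Almost all $n$ satisfy
$$(\log\log n)^{\eta-o(1)}\le\Delta_2(n)\le(\log\log n)^{0.6103},$$
by \cite{FGK} and \cite{BT1} respectively. The lower bound holds for every $r$, because $\Delta_r\ge\Delta_2$. In contrast with the mean value, the upper exponent need not grow with $r$.

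\begin{thm}\label{th2}
Let $r\ge2$. Then $\Delta_r(n)\le(\log\log n)^{1/2}$ for all $n$ outside a set of natural density zero.
\end{thm}

\begin{rk}
Our interest is in $r\ge3$, and the case $r=2$ is included because the proofs cover it. They give the exponent $r-0.504+o(1)$ in Theorem \ref{th1}. For $r=2$ this is incompatible with the lower bound $x(\log\log x)^{3/2}$ that is quoted in \cite{FKT} from a preliminary version of \cite{BT2}. That bound is not part of the published theorem of \cite{BT2}.
\end{rk}

{\bf Heuristic argument.} The following extends the picture given in \cite{FKT} for $r=2$. Put $K=\log\log x$ and place each prime factor $p$ of $n$ at the point $\log\log p$. These points resemble a Poisson process of intensity $1$ on $(0,K]$. Cut $(0,K]$ into consecutive intervals $I_r,I_{r-1},\dots,I_1$. For $j\ge2$, distribute the $N(I_j)$ primes of $I_j$ among only $j$ of the factors. By the pigeonhole principle, this contributes a factor of about
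$$j^{N(I_j)}e^{-(j-1)|I_j|}$$
to $\Delta_r(n)$. This quantity has mean $1$, and its mean comes from integers with $N(I_j)\approx j|I_j|$. Different choices of the $r-1$ cut points therefore involve essentially different integers, which explains a factor $K^{r-1}$. On $I_1$ the primes have their usual density, and they should contribute the normal order of $\Delta_r$.

\medskip

The main task is to show that there is no larger contribution. The arguments of \cite{KT,BT2} add one prime $p$ at a time, and exploit the fact that a shift by $\log p$ ranges over the line on which the numbers $\log d$ lie. For $r\ge3$ such a shift covers only one direction in $\R^{r-1}$. We work instead with the rank of a family of factorizations. We solve the linear conditions on the numbers $\log p$ for the largest possible primes, as Koukoulopoulos \cite[Section 3]{K} did for pairs of factorizations, and we record the outcome as a flag of subspaces, as in \cite{FGK}. This gives a first bound of size $e^{O(\sqrt K)}$, which we then apply to subintervals of $(0,K]$.

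On an interval of density $j\ge2$ we show that only $j$ factors matter, and that the pigeonhole bound is essentially sharp for them. The second step uses a device of Shmerkin and Solomyak \cite{SS}: one convolves a measure that is almost as spread out as possible with a measure that has some Fourier decay. On an interval of density $1$ we use a first moment bound of the kind developed in \cite{FGK}. It is made uniform in $r$ by a reduction modulo $2$, which is modelled on Minkowski's bound for the number of facets of a parallelohedron.

\section{Preliminary results}

{\bf Notation.} The integer $r\ge2$ is fixed, and implied constants may depend on it. The letter $c$ denotes a positive constant depending only on $r$, which may vary from line to line. We put $[j]=\{1,\dots,j\}$. A cube of side $w$ in $\R^n$ is a translate of $(0,w]^n$.

Let $A\subset\R$ be finite and $1\le j\le r$. A \emph{$j$-colouring} of $A$ is a map $\chi:A\to[j]$. Let $\vv_1,\dots,\vv_{j-1}$ be the standard basis of $\R^{j-1}$ and let $\vv_j=0$. These $j$ vectors are affinely independent over any field. Put
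$$\sigma(\chi)=\sum_{t\in A}e^t\vv_{\chi(t)},$$
and let $D_j(A;w)$ be the largest number of $j$-colourings for which $\sigma(\chi)$ lies in one cube of side $w$. This quantity is nondecreasing in $j$, $A$ and $w$, and
\begin{equation}\label{basic}
D_j(A\cup\{t\};w)\le jD_j(A;w),\qquad D_j(A;\lambda w)\le\lceil\lambda\rceil^{j-1}D_j(A;w).
\end{equation}
If $A$ and $B$ are disjoint, then by colouring $B$ first we see that
\begin{equation}\label{submult}
D_j(A\cup B;w)\le D_j(A;w)\,D_j\Bigl(B;w+\sum_{t\in A}e^t\Bigr).
\end{equation}

Let $\A$ be a Poisson process of intensity $1$ on $\R$. For $I=(a,b]$ put
$$N(I)=|\A\cap I|,\qquad D_j(I)=D_j(\A\cap I;e^a),\qquad W_j(I)=j^{N(I)}e^{-(j-1)|I|}.$$
The law of $D_j(I)$ depends only on $|I|$, and we write $S_j(L)=\E D_j((0,L])$. We have $\E W_j(I)=1$, and weighting by $W_j(I)$ changes the intensity on $I$ to $j$. By \eqref{basic}, $S_j(L)\le S_j(L+1)\ll S_j(L)$.

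\begin{lemma}\label{mecke}
Let $\Psi\ge0$ be a function of finite sets such that $\Psi(A\cup\{t\})\le j\Psi(A)$. Let $I$ be a bounded interval and write $\Psi=\Psi(\A\cap I)$. For nonnegative $g$ and $f$ we have
$$\E\Bigl[\Psi\sum_{\substack{t_1,\dots,t_k\in\A\cap I\\ \mathrm{distinct}}}g(t_1,\dots,t_k)\Bigr]\le j^k\,\E\Psi\int_{I^k}g,\qquad
\E\Bigl[\Psi\prod_{t\in\A\cap I}(1+f(t))\Bigr]\le e^{j\int_If}\,\E\Psi.$$
\end{lemma}

\begin{proof}
By the Mecke equation \cite[Chapter 4]{LP}, the first expectation equals the integral of $g(t_1,\dots,t_k)\,\E\Psi((\A\cap I)\cup\{t_1,\dots,t_k\})$. This gives the first bound. The second follows on expanding the product.
\end{proof}

The next lemma reduces both theorems to statements about $\A$.

\begin{lemma}\label{transfer}
Let $x\ge16$ and $K=\lceil\log\log x\rceil$. Then $\sum_{n\le x}\Delta_r(n)\asymp xS_r(K)$. Moreover, uniformly for $1\le Z\le\infty$,
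$$\sum_{n\le x}\min\{\Delta_r(n),Z\}\ll x\,\E\min\{D_r((0,K]),Z\}.$$
\end{lemma}

\begin{proof}
Divide $(0,\infty)$ into consecutive intervals $I_p$ of length $1/p$, one for each prime. By the prime number theorem,
\begin{equation}\label{mertens}
m(y):=\sum_{p\le y}\frac1p=\log\log y+c_0+O\bigl((\log y)^{-2}\bigr).
\end{equation}
Hence $e^{t-c_0}=\log p+O(e^{-t})$ for $t\in I_p$. Say that $A$ \emph{represents} the square-free integer $n$ if it consists of one point from each $I_p$ with $p\mid n$. The $r$-colourings of $A$ then correspond to the factorizations of $n$. So $\Delta_r(n)$ and $D_r(A;1)$ agree up to a factor
$$\ll\Bigl(1+\sum_{t\in A}e^{-t}\Bigr)^{r-1}\ll\prod_{t\in A}(1+e^{-t}).$$
If an interval $I$ is a union of intervals $I_p$, including all those with $p\mid n$, then $\A\cap I$ represents $n$ with probability $e^{-|I|}/n$.

Put $G(n)=\min\{\Delta_r(n),Z\}$, so that $G(mn)\le\tau_r(m)G(n)$ for coprime $m,n$. From $\log x\le x/n+\sum_{p^\nu\|n}\log p^\nu$ and $\sum_{p^\nu\le y}\tau_r(p^\nu)\log p^\nu\ll y$ we get
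$$\sum_{n\le x}G(n)\ll\frac x{\log x}\sum_{n\le x}\frac{G(n)}n\ll\frac x{\log x}\sum_{n\le x}\frac{\mu^2(n)G(n)}n.$$
In the last step we removed the square-full part of $n$. Taking $I=(0,m(x)]$, we find that the right side is
$$\ll x\,\E\Bigl[\min\{D_r(I),Z\}\prod_{t\in\A\cap I}(1+e^{-t})\Bigr].$$
Lemma \ref{mecke} and \eqref{basic} now give the upper bounds.

For the lower bound we may assume that $x$ is large. Let $y$ be a small fixed power of $x$. Take $I=(m(6r^2),m(y)]$ and $\Psi=D_r(\A\cap I;1)$, so that $\E\Psi\gg S_r(K)$. Consider the following three events for the points of $\A\cap I$: some $I_p$ contains two of them; $\sum e^{-t}>6r$; $\sum e^t>6re^{m(y)}$. By Lemma \ref{mecke}, each contributes at most one sixth of $\E\Psi$. Outside these events, $\A\cap I$ represents an integer $n\le y^{O(1)}\le x^{1/3}$ with $\Delta_r(n)\gg\Psi$. Hence
$$\sum_{n\le x^{1/3}}\frac{\Delta_r(n)}n\gg S_r(K)\log x.$$
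To conclude, sum $\Delta_r(np)\ge\Delta_r(n)$ over these $n$ and over the primes $p\in(\sqrt x,x/n]$.
\end{proof}

\begin{rk}\label{poly}
In the setting of Corollary \ref{cor1}, $\rho(p^\nu)$ is bounded, and the prime ideal theorem gives the analogue of \eqref{mertens} for $\sum_{p\le y}\rho(p)/p$. The same argument, with intervals $I_p$ of length $\rho(p)/p$, therefore shows that $\sum_{n\le x}\Delta_r(n)\rho(n)/n\ll_F S_r(K)\log x$.
\end{rk}

Now let $L\ge1$ be an integer and consider $\A\cap(0,L]$. The \emph{level} of a point $t$ is $\lceil t\rceil$, and $N_s$ is the number of points of level $s$. We write $\PP_*$ and $\E_*$ for probability and expectation given $N_1,\dots,N_L$. Under $\PP_*$ we may label the points so that they are independent, each being uniform in a fixed level. Colourings and other objects indexed by the points are then understood to be indexed by the labels.

Suppose that each point $t$ carries a vector $M_t\in\Z^n$. The \emph{flag} of this family is $V_1\supset\dots\supset V_L$, where $V_s$ is the real span of the $M_t$ with $\lceil t\rceil\ge s$.

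\begin{lemma}\label{flag}
{\rm(a)} For a fixed family $(M_t)$ and a cube $Q$ of side $w\ge1$,
$$\PP_*\Bigl(\sum_te^tM_t\in Q\Bigr)\le(ew)^n\exp\Bigl(-\sum_{s=1}^L\dim V_s\Bigr).$$
{\rm(b)} Families with values in a given set of $R$ vectors have at most $(LR+1)^n$ different flags.
\end{lemma}

\begin{proof}
Going down through the levels, choose a set $P$ of $d=\dim V_1$ points such that, for each $s$, the $M_t$ with $t\in P$ and $\lceil t\rceil\ge s$ form a basis of $V_s$. The levels and vectors of these points determine the flag, which proves (b). Also $\sum_{t\in P}\lceil t\rceil=\sum_s\dim V_s$.

The matrix with columns $M_t$, $t\in P$, has a $d\times d$ minor of absolute value at least $1$. So, once the other points are fixed, the event in (a) confines $(e^t)_{t\in P}$ to a set of volume at most $w^d$. The density of $e^t$ is at most $e^{1-\lceil t\rceil}$, and (a) follows.
\end{proof}

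\section{Lower bounds}

Each additional colour gains a factor $K$.

\begin{lemma}\label{lower}
For $3\le j\le r$ and $K\ge2$ we have $S_j(K)\gg KS_{j-1}(K/2)$.
\end{lemma}

\begin{proof}
We may assume that $K$ is an integer. Let $C$ be a large constant. For an integer $1\le T\le K/2$, let $E_T^-$ be the event that
$$\sum_{t\in\A\cap(0,T]}e^t\le Ce^T\quad\text{and}\quad N((T-i,T])\ge(j-\tfrac13)i-C\quad(1\le i\le T).$$
Let $E_T^+$ be the event that $N((T,T+i])\le(j-\frac23)i+C$ for $1\le i\le K-T$.

When the intensity is $j$, the inequalities of Markov and Chernoff show that $E_T^-$ has probability at least $1/2$. That is, $\E[W_j((0,T])\one_{E_T^-}]\ge1/2$. Next, apply Lemma \ref{mecke} to $D_{j-1}((T,K])$, with $f$ equal to a small constant $\lambda$ on $(T,T+i]$ and zero elsewhere. The failure of $E_T^+$ contributes to $S_{j-1}(K-T)$ a proportion of at most
$$\sum_{i\ge1}(1+\lambda)^{-(j-2/3)i-C}e^{(j-1)\lambda i}\le\frac12.$$

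Take $D_{j-1}((T,K])$ colourings of $\A\cap(T,K]$ that use only $j-1$ colours and have sums in one cube of side $e^T$. Combine them with all $j$-colourings of $\A\cap(0,T]$. On $E_T^-$ the resulting sums lie in a cube of side $(C+1)e^T$, and so
$$D_j((0,K])\gg W_j((0,T])\,D_{j-1}((T,K]).$$
If $T<T'$ and both $E_T^+$ and $E_{T'}^-$ hold, then $T'-T\le6C$. Hence at most $6C+1$ of the events $E_T^-\cap E_T^+$ hold at once. By independence,
$$S_j(K)\gg\sum_{T}\E\bigl[W_j((0,T])\one_{E_T^-}\bigr]\,\E\bigl[D_{j-1}((T,K])\one_{E_T^+}\bigr]\gg KS_{j-1}(K/2).\qedhere$$
\end{proof}

By \eqref{fkt} and Lemma \ref{transfer} we have $S_2(K)\gg_\epsilon K^{1+\eta-\epsilon}$. Applying Lemma \ref{lower} $r-2$ times, and then Lemma \ref{transfer} again, we obtain the lower bound in Theorem \ref{th1}.

\section{Upper bounds}

From now on all intervals have the form $(a,b]$ with integers $a$ and $b$. Definitions made for $(0,L]$ extend to other intervals by translating the points.

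We begin with a moment estimate. Fix $N_1,\dots,N_L$, with sum $N$, and let $\X$ be a set of $j$-colourings, where $2\le j\le r$. Let $D(\X)$ be the largest number of $\chi\in\X$ with $\sigma(\chi)$ in one unit cube. Given subspaces $\R^{j-1}\supset U_1\supset\dots\supset U_L$ and vectors $\boldsymbol u_t\in\R^{j-1}$, put
\begin{equation}\label{lists}
J_s=1+\dim U_s,\qquad B_t=\{z\in[j]:\vv_z\in\boldsymbol u_t+U_{\lceil t\rceil}\}.
\end{equation}
Affine independence gives $|B_t|\le J_{\lceil t\rceil}$. Define
$$\Lambda(\X)=\max\,\Bigl|\X\cap\prod_tB_t\Bigr|\exp\Bigl(-\sum_{s=1}^L(J_s-1)\Bigr),$$
the maximum being over all $(U_s)$ and $(\boldsymbol u_t)$.

\begin{lemma}\label{moment}
We have $(\E_*D(\X)^2)^{1/2}\le(N+2)^re^{O(\sqrt L)}\Lambda(\X)$.
\end{lemma}

\begin{proof}
Let $q=\lceil\sqrt L\rceil+1$. For a unit cube $Q$, let $D_Q$ be the number of $\chi\in\X$ with $\sigma(\chi)\in Q$. To $(\chi_1,\dots,\chi_q)\in\X^q$ attach the vectors $M_t=(\vv_{\chi_1(t)},\dots,\vv_{\chi_q(t)})$, each made of $q$ blocks. We count the $q$-tuples with a given flag $(V_s)$.

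Let $U_{s,i}$ consist of the $i$-th blocks of those vectors of $V_s$ whose first $i-1$ blocks vanish. Then $U_{1,i}\supset\dots\supset U_{L,i}$ and $\sum_i\dim U_{s,i}=\dim V_s$. Once $\chi_1,\dots,\chi_{i-1}$ are known, the condition $M_t\in V_{\lceil t\rceil}$ confines $\vv_{\chi_i(t)}$ to one coset of $U_{\lceil t\rceil,i}$. So there are at most $\Lambda(\X)\exp(\sum_s\dim U_{s,i})$ choices for $\chi_i$. The number of $q$-tuples is therefore at most $\Lambda(\X)^q\exp(\sum_s\dim V_s)$. Both parts of Lemma \ref{flag} now give
$$\E_*D_Q^q\le\bigl(e(Lr^q+1)\bigr)^{qr}\Lambda(\X)^q.$$

The possible values of $\sigma(\chi)$ are covered by at most $(Ne^L+2)^r$ fixed cubes of the integer grid, and every unit cube is covered by at most $2^r$ grid cubes. Hence
$$(\E_*D(\X)^q)^{1/q}\le2^r(Ne^L+2)^{r/q}\bigl(e(Lr^q+1)\bigr)^r\Lambda(\X),$$
which implies the lemma.
\end{proof}

A \emph{profile} is a sequence of integers $r\ge J_1\ge\dots\ge J_L\ge1$. Put
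$$W(J)=\prod_{s=1}^LJ_s^{N_s}e^{-(J_s-1)}.$$
Weighting by $W(J)$ gives the law $\PP_J$ of a Poisson process with intensity $J_s$ on level $s$. It does not change $\PP_*$.

\begin{lemma}\label{apriori}
For every event $E$ determined by $\A\cap(0,L]$ we have
$$\E\bigl[D_r((0,L])\one_E\bigr]\le e^{O(\sqrt L)}\max_J\PP_J(E)^{1/2}.$$
In particular, $S_r(L)\le e^{O(\sqrt L)}$.
\end{lemma}

\begin{proof}
We always have $\Lambda(\X)\le\sum_JW(J)$. By Lemma \ref{moment} and the Cauchy--Schwarz inequality, the left side is at most
$$e^{O(\sqrt L)}\sum_J\E_J\bigl[(N+2)^r\,\PP_*(E)^{1/2}\bigr].$$
Apply the Cauchy--Schwarz inequality again, and note that there are at most $(L+1)^r$ profiles.
\end{proof}

Next we describe the typical behaviour of an interval on which the points have density $j$. Let $\delta$ and $\beta$ be small positive constants depending only on $r$. They are chosen in Section \ref{regular}, first $\delta$ and then $\beta$. An interval $I$ is \emph{$j$-regular} if
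$$\bigl|N(I')-j|I'|\bigr|\le\beta|I|\quad\text{for all intervals }I'\subset I.$$
In Lemmas \ref{standard}, \ref{smooth} and \ref{entropy} we assume that $L$ is large and that $N_1,\dots,N_L$ make $(0,L]$ $j$-regular. The proofs of Lemmas \ref{standard}--\ref{patterns} are postponed to Section \ref{regular}.

For $j\ge2$, call an $r$-colouring of $\A\cap(0,L]$ \emph{standard} if there is a set $\C$ of $j$ colours, its \emph{palette}, with two properties. At most $\delta L$ points have colours outside $\C$. Each colour of $\C$ is given to more than $\delta L$ points of $(0,\lfloor L/2\rfloor]$.

\begin{lemma}\label{standard}
Let $2\le j\le r$. With $\PP_*$-probability at least $1-e^{-cL}$ the following hold.

{\rm(a)} In each unit cube, $\sigma(\chi)$ lies for at most $W_j((0,L])$ non-standard colourings $\chi$.

{\rm(b)} We have $|\sum_t\epsilon_te^t|>r$ whenever $\epsilon_t\in\{-1,0,1\}$, at most $2\delta L$ of the $\epsilon_t$ are nonzero, and $\epsilon_t\ne0$ for some $t>\lfloor L/2\rfloor$.
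\end{lemma}

Let $\nu_I$ be the distribution on $\R^{j-1}$ of $\sigma(\chi)$, where $\chi$ is a uniformly random $j$-colouring of $\A\cap I$. Let $\phi_s$ be the uniform probability density on $(0,e^s]^{j-1}$, and put $\Phi_s=\phi_s*\phi_s$.

\begin{lemma}\label{smooth}
Let $2\le j\le r$. With $\PP_*$-probability at least $1-e^{-cL}$ we have
$$\|\nu_{(0,L]}*(\Phi_0-\Phi_1)\|_\infty\le L^{-2}e^{-(j-1)L}.$$
\end{lemma}

A \emph{pattern} is a map $\omega:[5]\to[r]$. Let $M(\omega)$ be the matrix with rows $\vv_{\omega(i)}-\vv_{\omega(1)}$, $1\le i\le5$. For a real vector space $V$ spanned by such matrices, let $H(V)$ be the number of distinct matrices $M(\omega)$ in $V$, including zero, and put
$$\gamma(V)=\dim V-\log H(V).$$
Call two indices in $[5]$ equivalent if the corresponding rows agree in every matrix of $V$, and let $k(V)$ be the number of equivalence classes.

Five $r$-colourings $\chi_1,\dots,\chi_5$ define the pattern $\omega_t(i)=\chi_i(t)$ at each point $t$. Their flag is the flag $(V_s)$ of the family $(M(\omega_t))$. Thus $k(V_s)$ is the number of distinct restrictions of these colourings to $(s-1,L]$.

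\begin{lemma}\label{entropy}
Let $j=1$. With $\PP_*$-probability at least $1-e^{-cL}$, any five $r$-colourings whose sums lie in one unit cube satisfy $\sum_{s=1}^L\gamma(V_s)\le L/2000$.
\end{lemma}

\begin{lemma}\label{patterns}
Let $V$ be spanned by matrices $M(\omega)$, and let $d=\dim V$. Then $H(V)\le2^{d+1}-1$. If $k(V)\ge d+2$, then $H(V)\le2,\,5,\,13$ for $d=1,\,2,\,3$ respectively.
\end{lemma}

Call an interval \emph{exceptional} if it is $j$-regular for some $j\in[r]$, but a conclusion of Lemma \ref{standard}, \ref{smooth} or \ref{entropy} for this $j$ fails on it. Lemma \ref{apriori} shows that
\begin{equation}\label{exc}
\E\bigl[D_r(I)\one_{I\text{ is exceptional}}\bigr]\le e^{-c|I|}
\end{equation}
when $|I|$ is large.

Let $\ell$ be a large integer and put $L_0=\lceil4(r+1)/\beta\rceil\ell$. For an interval $R$, let $G_j(R)$ be the following event: every unit interval in $R$ contains at most $\ell$ points, and every interval in $R$ of length at least $L_0$ is $j$-regular and not exceptional.

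\begin{lemma}\label{runj}
For $2\le j\le r$ we have $\E[D_r(R)\one_{G_j(R)}]\le e^{O(\sqrt\ell)}\log(3|R|)$.
\end{lemma}

\begin{proof}
Let $R=(0,L]$. By Lemma \ref{apriori} we may assume that $L\ge2L_0$. Suppose that $G_j(R)$ holds.

Put $b=L-L_0$ and let $0\le a\le b$. For $a\le s<b$, Lemma \ref{smooth} on the interval $(s,L]$ gives, after rescaling,
\begin{align*}
\|\nu_{(s,L]}*\Phi_s\|_\infty&\le\|\nu_{(s,L]}*\Phi_{s+1}\|_\infty+(L-s)^{-2}e^{-(j-1)L}\\
&\le\|\nu_{(s+1,L]}*\Phi_{s+1}\|_\infty+(L-s)^{-2}e^{-(j-1)L}.
\end{align*}
Sum this over $s$. Since $D_j((s,L])\asymp j^{N((s,L])}e^{(j-1)s}\|\nu_{(s,L]}*\Phi_s\|_\infty$, we obtain
\begin{equation}\label{Y}
D_j((a,L])\ll Y_a:=W_j((a,L])+W_j((a,b])\,D_j((b,L]).
\end{equation}
The variable $Y_a$ depends only on $\A\cap(a,L]$, and its unconditional mean is at most $1+S_r(L_0)$.

Put $L^{(i)}=\lfloor L/2^i\rfloor$, and let $m$ be the first index with $L^{(m)}<L_0$. Fix a unit cube and consider the $r$-colourings with sums in it. The \emph{class} of such a colouring is the least $i<m$ for which its restriction to $(0,L^{(i)}]$ is not standard. If there is no such $i$, the class is $m$. By Lemma \ref{standard}(a), class $0$ has at most $W_j(R)$ members.

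Consider a class $i\ge1$, and put $a=L^{(i)}$. The restrictions of a member to $(0,L^{(h)}]$, $h<i$, all have the same palette $\C$. Indeed, a colour in the palette of $(0,L^{(h)}]$ occurs more than $\delta L^{(h+1)}$ times in $(0,L^{(h+1)}]$, so it belongs to the next palette. Fix $\C$, which can be done in at most $2^r$ ways.

We claim that, for each colour $z\notin\C$, all members give the colour $z$ to the same points of $(a,L]$. For any two members, the sums of $e^t$ over the points of colour $z$ differ by at most $r$. If these two sets of points differ on $(a,L]$, then the largest point of their symmetric difference lies in $(L^{(h+1)},L^{(h)}]$ for some $h<i$. The symmetric difference has at most $2\delta L^{(h)}$ points. This contradicts Lemma \ref{standard}(b) on $(0,L^{(h)}]$, and the claim follows.

The remaining points of $(a,L]$ receive colours from $\C$. The points of $(0,a]$ satisfy $1+\sum e^t\le3\ell e^a$. So by \eqref{basic} the members have at most $(3\ell)^rD_j((a,L])$ restrictions to $(a,L]$. Each restriction extends in at most $W_j((0,a])$ ways if $i<m$, by Lemma \ref{standard}(a), and in at most $D_r((0,a])$ ways if $i=m$. Using \eqref{Y}, we conclude that on $G_j(R)$
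$$D_r(R)\ll W_j(R)+\ell^r\sum_{1\le i<m}W_j((0,L^{(i)}])\,Y_{L^{(i)}}+\ell^rD_r((0,L^{(m)}])\,Y_{L^{(m)}}.$$
The two factors in each product are independent. The right side therefore has mean $\ll m\ell^rS_r(L_0)^2$, and Lemma \ref{apriori} finishes the proof.
\end{proof}

Put $\theta=0.496$.

\begin{lemma}\label{run1}
We have $\E[D_r(R)\one_{G_1(R)}]\le e^{O(\sqrt\ell)}|R|^\theta$.
\end{lemma}

\begin{proof}
Let $R=(0,L]$, suppose that $G_1(R)$ holds, and fix a unit cube. A \emph{cell} is a nonempty set consisting of all $r$-colourings that have their sum in this cube and a prescribed restriction to $(u,L]$, for some real $u$. If a cell has at least two members, let $t$ be the largest point at which they do not all agree. The colour of $t$ \emph{splits} the cell into smaller cells. The \emph{height} of the cell is $\lceil t\rceil$ if $\lceil t\rceil\ge L_0$. All other cells, including singletons, have height $0$.

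Let $\G$ be a cell of height $h>0$. Its members agree on $(h,L]$, so Lemma \ref{entropy} applies to their restrictions to $(0,h]$. Thus any five members satisfy
\begin{equation}\label{ent}
\sum_{s\le h}\gamma(V_s)\le h/2000.
\end{equation}
The function $d-\log(2^{d+1}-1)$ is increasing for $d\ge1$. By Lemma \ref{patterns}, $k(V)\ge3$ therefore implies $\gamma(V)\ge\min\{1-\log2,\,2-\log7\}>0.05$. If $\G$ split into three or more cells, members of three of them would violate \eqref{ent}. So every cell of positive height splits into exactly two cells.

We claim that $\G$ can be partitioned into two or three smaller cells whose heights $h'$ satisfy
\begin{equation}\label{cut}
\sum\sqrt{h'}\le0.99\sqrt h.
\end{equation}
Split $\G$, and continue by always splitting a cell of largest height. Let $h_2\ge h_3\ge h_4$ be the heights of the next three cells to be split. If only cells of height $0$ remain, we stop and set the remaining $h_i$ equal to $0$. If $h_3=0$ the claim is clear, so suppose that $h_3>0$. After the first split, the left side of \eqref{cut} is at most $\sqrt{h_2}+\sqrt{h_3}$. After the second, it is at most $\sqrt{h_3}+2\sqrt{h_4}$. If the claim fails, then with $y=\sqrt{h_3/h}$ we have
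\begin{equation}\label{fail}
\sqrt{h_2/h}>0.99-y,\qquad2\sqrt{h_4/h}>0.99-y.
\end{equation}

Choose one member from each of the four or five final cells, repeating one if necessary. Then $k(V_s)\ge2$ for $s\le h$, and $k(V_s)\ge i+1$ for $s\le h_i$. The first split has only two parts, so $\dim V_s=1$ forces $k(V_s)=2$. Lemma \ref{patterns} now shows that $\gamma(V_s)$ is at least
$$1-\log3,\qquad2-\log7,\qquad3-\log15,\qquad2-\log5$$
when $k(V_s)$ is at least $2,3,4,5$ respectively. Put
$$a_1=\log3-1=0.09861\ldots,\quad a_2=1-\log\tfrac73=0.15270\ldots,\quad a_3=1-\log\tfrac{15}7=0.23785\ldots.$$
The four lower bounds start at $-a_1$ and increase successively by $a_2$, $a_3$ and $a_1$. So \eqref{ent} gives
$$a_2h_2+a_3h_3+a_1h_4\le(a_1+0.0005)h<0.0992\,h.$$
In particular $y<0.99$. But then \eqref{fail} yields
$$\frac{a_2h_2+a_3h_3+a_1h_4}h\ge\Bigl(a_2+\frac{a_1}4\Bigr)(0.99-y)^2+a_3y^2\ge0.99^2\,\frac{(a_2+a_1/4)a_3}{a_2+a_1/4+a_3}>0.0995.$$
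This contradiction proves the claim.

By H\"older's inequality, \eqref{cut} implies that
$$\sum(h')^\theta\le3^{1-2\theta}0.99^{2\theta}h^\theta<0.999\,h^\theta.$$
Since $h\ge L_0$ is large, it follows that $\sum((h')^\theta+1)\le h^\theta+1$. A cell of height $0$ has at most $D_r((0,L_0])$ members. By induction on the number of members, a cell of height $h$ has at most $(h^\theta+1)D_r((0,L_0])$ members. Hence $D_r(R)\le(L^\theta+1)D_r((0,L_0])$ on $G_1(R)$. Take expectations and use Lemma \ref{apriori}.
\end{proof}

We can now put the pieces together.

\begin{proof}[Proof of the upper bound in Theorem \ref{th1}]
Let $K$ be a large integer. Put $S=S_r(K)$ and
$$\ell=\lceil C_0\log(KS)\rceil,$$
where $C_0$ is a large constant. By Lemma \ref{apriori}, $\ell\ll\sqrt K$. Let $n=\lfloor K/\ell\rfloor$, and call $I_i=((i-1)\ell,i\ell]$, $1\le i\le n$, the \emph{blocks}. Let $G$ be the event that the following hold.
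\begin{enumerate}
\item Every unit interval in $(0,K]$ contains at most $\ell$ points.
\item No interval in $(0,K]$ of length at least $\ell$ is exceptional.
\item For each $1\le i<n$ there is $j_i\in[r]$ with
$$N(I_i)\ge(j_i-\beta/2)\ell\quad\text{and}\quad N(I_{i+1})\le(j_i+\beta/2)\ell.$$
\end{enumerate}
When (1) holds, \eqref{basic} and \eqref{submult} give
\begin{equation}\label{split}
D_r((a,a''])\le(3\ell)^rD_r((a,a'])\,D_r((a',a''])\qquad(0\le a\le a'\le a''\le K).
\end{equation}

We first bound the contribution to $S$ of the complement of $G$. By Lemma \ref{mecke}, with $f$ the indicator function of a unit interval, the failure of (1) contributes $\ll K2^{-\ell}S$. Next, let $J$ be a profile on $(0,2\ell]$. Under $\PP_J$, the first block has mean count at least $J_\ell\ell$ and the second has mean count at most $J_\ell\ell$. So the condition in (3) holds for them, with $j_1=J_\ell$, with probability at least $1-e^{-c\ell}$. By Lemma \ref{apriori}, a failure of (3) at $i$ therefore contributes at most $e^{-c\ell}$ to the mean of $D_r(I_i\cup I_{i+1})$. The corresponding bound for (2) is \eqref{exc}. In both cases we use \eqref{split} to separate the offending interval from the intervals on its two sides. By independence,
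$$\E\bigl[D_r((0,K])\one_{G^c}\bigr]\ll K2^{-\ell}S+K^2\ell^{2r}S^2e^{-c\ell}\ll1,$$
provided that $C_0$ is large enough.

Now suppose that $G$ holds. Comparing the two bounds for $N(I_{i+1})$ shows that $j_1\ge\dots\ge j_{n-1}$. There are at most $K^{r-1}$ such sequences. Fix one. For each value $j$ that it takes, let $i'$ and $i''$ be the first and last indices with $j_i=j$, and put $R_j=(i'\ell,i''\ell]$. Every block in $R_j$ contains $j\ell$ points, up to an error of at most $\beta\ell/2$. Hence every interval $I'\subset R_j$ satisfies
$$\bigl|N(I')-j|I'|\bigr|\le\beta|I'|/2+2(r+1)\ell.$$
It follows that $G_j(R_j)$ holds whenever $R_j$ is nonempty. The rest of $(0,K]$ is a union of at most $r+1$ intervals of length at most $2\ell$.

Apply \eqref{split} to this partition. Independence and Lemmas \ref{apriori}, \ref{runj} and \ref{run1} show that each sequence contributes at most $K^\theta e^{O(\sqrt\ell)}$ to $S$. Therefore
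$$S\le K^{r-1+\theta}\exp\bigl\{O\bigl(\sqrt{\log K+\log S}\bigr)\bigr\}.$$
This forces $\log S\ll\log K$, and then
$$S_r(K)\le K^{r-1+\theta}e^{O(\sqrt{\log K})}\ll K^{r-1/2}.$$
The result follows from Lemma \ref{transfer}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th2}]
Let $K=\lceil\log\log x\rceil$ and $\ell=\lceil C_0\log K\rceil$. By Chernoff's inequality and Lemma \ref{entropy}, the event $G_1((0,K])$ fails with probability $\ll K^4e^{-c\ell}\le1/K$ if $C_0$ is large. With $Z=K^{0.499}$, Lemma \ref{run1} gives
$$\E\min\{D_r((0,K]),Z\}\ll1+K^\theta e^{O(\sqrt{\log K})}=o(Z).$$
By Lemma \ref{transfer}, only $o(x)$ integers $n\le x$ have $\Delta_r(n)\ge Z$. Finally, $Z\le(\log\log n)^{1/2}$ for $\sqrt x<n\le x$ when $x$ is large.
\end{proof}

\section{Estimates for regular intervals}\label{regular}

It remains to prove Lemmas \ref{standard}--\ref{patterns}. In this section, the constants $c_1,c_2,c_3,\delta,\kappa$ and all implied constants are independent of $\beta$. We take $\beta$ small in terms of them, and $L$ large in terms of $\beta$. Regularity gives $N\le(r+1)L$, so the factor $(N+2)^re^{O(\sqrt L)}$ in Lemma \ref{moment} is at most $e^{\beta L}$.

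For distinct $i,j\in[r]$ we have $j\log(i/j)-(i-j)\le-c_1$ with some $c_1>0$. A profile is constant on each of at most $r$ intervals. So if $(0,L]$ is $j$-regular, then for every profile $J$ and all $0\le m'\le m\le L$,
\begin{equation}\label{penalty}
\sum_{m'<s\le m}\Bigl(N_s\log\frac{J_s}j-(J_s-j)\Bigr)\le-c_1\bigl|\{m'<s\le m:J_s\ne j\}\bigr|+O(\beta L).
\end{equation}

\begin{proof}[Proof of Lemma \ref{standard}]
We begin with (b). The number of admissible vectors $(\epsilon_t)$ is at most
$$\sum_{i\le2\delta L}\binom Ni2^i\le\delta^{-2\delta L}(1+2\delta)^N.$$
We fix $\delta\le1/8$ so small that this is at most $e^{L/4}$. By Lemma \ref{flag}(a), each vector violates (b) with probability $\ll e^{-L/2}$. This proves (b).

For (a), let $\X$ be the set of non-standard $r$-colourings. We show that
\begin{equation}\label{nonstd}
\Lambda(\X)\le W_j((0,L])\,e^{-c_2L+O(\beta L)}
\end{equation}
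for some $c_2>0$. Then (a) follows from Lemma \ref{moment} and Markov's inequality.

Fix $(U_s)$ and $(\boldsymbol u_t)$, and define $J$ and $(B_t)$ by \eqref{lists}, with $r$ colours. Let $L^*$ be the number of $s$ with $J_s\ne j$. By \eqref{penalty},
$$\Bigl|\prod_tB_t\Bigr|e^{-\sum_s(J_s-1)}=W(J)\prod_t\frac{|B_t|}{J_{\lceil t\rceil}}\le W_j((0,L])\,e^{-c_1L^*+O(\beta L)}\prod_t\frac{|B_t|}{J_{\lceil t\rceil}}.$$
This is acceptable if $L^*\ge\delta L/(4r)$. Otherwise, at most $jL^*+2\beta L\le\delta L/2$ points have $J_{\lceil t\rceil}\ne j$.

Call $t$ \emph{full} if $|B_t|=J_{\lceil t\rceil}=j$. If more than $\delta L$ points are not full, then the last product is at most $(1-1/j)^{\delta L/2}$, which is again acceptable. So suppose that at most $\delta L$ points are not full.

For a full point, $U_{\lceil t\rceil}$ is spanned by the differences $\vv_z-\vv_{z'}$ with $z,z'\in B_t$. As $j\ge2$, this space determines $B_t$, by affine independence. The spaces $U_s$ of dimension $j-1$ are nested, hence equal. So all full points have the same set $B_t=\C$.

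Every colouring in $\prod_tB_t$ thus has at most $\delta L$ points with colours outside $\C$. At least $jL/4$ full points lie in $(0,\lfloor L/2\rfloor]$. By Chernoff's inequality, a uniformly random element of $\prod_tB_t$ gives some colour of $\C$ to at most $L/8$ of them with probability at most $je^{-L/32}$. Hence at most this proportion of $\prod_tB_t$ lies in $\X$, and \eqref{nonstd} follows.
\end{proof}

\begin{proof}[Proof of Lemma \ref{smooth}]
Put $\kappa=c_1/(r+c_1)$. We first show that, for $1\le m\le L$ and $0\le m'\le\kappa m$,
\begin{equation}\label{gap}
\E_*\|\nu_{(m',m]}*(\phi_0+\phi_1)\|_\infty\le e^{-(j-1)m+O(\beta L)}.
\end{equation}
Apply Lemma \ref{moment} on $(0,m]$ to all $j$-colourings of the points in $(m',m]$, with the levels up to $m'$ left empty. It bounds the left side by $e^{-(j-1)m+O(\beta L)}$ times the maximum, over profiles with $J_1\le j$, of
$$\exp\Bigl\{\sum_{s\le m'}(j-J_s)+\sum_{m'<s\le m}\Bigl(N_s\log\frac{J_s}j-(J_s-j)\Bigr)\Bigr\}.$$
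If the first sum vanishes, the exponent is at most $O(\beta L)$ by \eqref{penalty}. If not, then $J_s<j$ for all $s>m'$, and the exponent is at most $rm'-c_1(m-m')+O(\beta L)\le O(\beta L)$. This proves \eqref{gap}.

Let $m_1=\lfloor\kappa L\rfloor$ and $m_2=\lfloor\kappa m_1\rfloor$. Write $\nu_{(0,L]}=\nu_1*\nu_2*\nu_3$, where the three factors correspond to $(0,m_2]$, $(m_2,m_1]$ and $(m_1,L]$. They are independent under $\PP_*$. Put $\psi=\phi_0-\phi_1$. Since $\Phi_0-\Phi_1=\psi*(\phi_0+\phi_1)$, Young's inequality and \eqref{gap} give
\begin{equation}\label{young}
\E_*\|\nu_{(0,L]}*(\Phi_0-\Phi_1)\|_\infty\le e^{-(j-1)L+O(\beta L)}\,\E_*\|\nu_1*\nu_2*\psi\|_1.
\end{equation}

Next we claim that, for some $c_3>0$ and all $\xi\in\R^{j-1}$,
\begin{equation}\label{decay}
|\widehat\psi(\xi)|^2\,\E_*|\widehat\nu_1(\xi)|^2\ll e^{-c_3m_2}\bigl(|\widehat\phi_0(\xi)|^2+|\widehat\phi_1(\xi)|^2\bigr).
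\end{equation}
If $\|\xi\|_\infty\le e^{-m_2/2}$, this holds because $\widehat\psi(\xi)\ll\|\xi\|_\infty$ and $|\widehat\phi_0(\xi)|\gg1$. Otherwise $|\xi_z|>e^{-m_2/2}$ for some coordinate $z$. The factor of $|\widehat\nu_1(\xi)|^2$ that comes from a point $t$ is
$$\Bigl|\frac1j\sum_{z'=1}^j\exp(ie^t\xi\cdot\vv_{z'})\Bigr|^2\le1-\frac2{j^2}\bigl(1-\cos(\xi_ze^t)\bigr).$$
If $\lceil t\rceil>3m_2/4$, then integration by parts gives $\E_*\cos(\xi_ze^t)\ll e^{-m_2/4}$. The factor then has mean at most $1-j^{-2}$. By regularity, there are at least $m_2/4$ such points in $(0,m_2]$. They are independent, and \eqref{decay} follows.

By Plancherel's theorem, \eqref{decay} and \eqref{gap},
\begin{align*}
\E_*\|\nu_1*\nu_2*\psi\|_2^2&\ll e^{-c_3m_2}\,\E_*\bigl(\|\nu_2*\phi_0\|_2^2+\|\nu_2*\phi_1\|_2^2\bigr)\\
&\ll e^{-c_3m_2}\,\E_*\|\nu_2*(\phi_0+\phi_1)\|_\infty\le e^{-(j-1)m_1-c_3m_2+O(\beta L)}.
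\end{align*}
The function $\nu_1*\nu_2*\psi$ is supported in a cube of side $O(Le^{m_1})$. So the Cauchy--Schwarz inequality gives
$$\E_*\|\nu_1*\nu_2*\psi\|_1\le e^{-c_3m_2/2+O(\beta L)}.$$
Since $m_2=\kappa^2L+O(1)$, the lemma follows from \eqref{young} and Markov's inequality.
\end{proof}

\begin{proof}[Proof of Lemma \ref{entropy}]
The sums of five colourings can lie in one unit cube only if all entries of $\sum_te^tM(\omega_t)$ lie in $[-1,1]$. This condition depends only on the family $(M(\omega_t))$.

Fix a flag. It is constant on each of $O(1)$ intervals, so by $1$-regularity the number of families with this flag is at most
$$\prod_sH(V_s)^{N_s}\le e^{O(\beta L)}\prod_sH(V_s).$$
By Lemma \ref{flag}(a), the probability that one of them satisfies the condition is
$$\ll\exp\Bigl(-\sum_s\gamma(V_s)+O(\beta L)\Bigr).$$
Now sum over the flags with $\sum_s\gamma(V_s)>L/2000$. By Lemma \ref{flag}(b) there are $L^{O(1)}$ of them.
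\end{proof}

\begin{proof}[Proof of Lemma \ref{patterns}]
Constant patterns give the zero matrix, and distinct non-constant patterns give distinct nonzero matrices. Reduce the matrices $M(\omega)\in V$ modulo $2$. The reductions span an $\mathbb F_2$-space $\overline V$ of dimension at most $d$. A nonzero row of a reduction determines the unordered pair $\{\omega(1),\omega(i)\}$.

If $\omega$ takes at least three values, its reduction therefore determines $\omega$, and it has rank at least $2$. If $\omega$ takes exactly two values $z,z'$, then
$$M(\omega)=\pm\one_T\otimes(\vv_z-\vv_{z'}),\qquad T=\{i:\omega(i)\ne\omega(1)\}.$$
In this case the reduction has rank $1$, and it comes from exactly two patterns. Let $h$ be the number of reductions of rank $1$. Then
$$H(V)\le2^d+h\quad\text{and}\quad h\le2^d-1,$$
which proves the first assertion. Suppose from now on that $k(V)\ge d+2$.

If $d=1$ and $h=1$, then $V$ is spanned by a two-valued pattern, so $k(V)=2$. Hence $h=0$ and $H(V)\le2$.

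Let $d=2$. If $h\le1$ we are done. Otherwise $V$ is spanned by the matrices $M_1,M_2$ of two two-valued patterns, with sets $T_1,T_2$. Since $k(V)\ge4$, there are indices $i_{00},i_{01},i_{10},i_{11}$ that realize all four possibilities for membership in $T_1$ and $T_2$. If $M(\omega)=\lambda_1M_1+\lambda_2M_2$, then
$$\vv_{\omega(i_{00})}+\vv_{\omega(i_{11})}=\vv_{\omega(i_{01})}+\vv_{\omega(i_{10})}.$$
Affine independence gives $\omega(i_{00})\in\{\omega(i_{01}),\omega(i_{10})\}$, that is, $\lambda_1\lambda_2=0$. By the first assertion, each of these two lines contains at most two nonzero matrices $M(\omega)$. So $H(V)\le5$.

Finally, let $d=3$ and $k(V)=5$, and suppose that $H(V)\ge14$. Then $h\ge6$. Thus $\overline V$ has dimension $3$, and at most one of its elements has rank greater than $1$. The sum of two matrices of rank $1$ has rank $2$ unless they share a factor.

Suppose that two elements $A=f\otimes g$ and $A'=f'\otimes g'$ of $\overline V$ share no factor. Then $A+A'$ is the only element of rank greater than $1$. Each of the four elements of $\overline V$ outside the span of $A$ and $A'$ must then share a factor with both $A$ and $A'$. But only $f\otimes g'$ and $f'\otimes g$ do so, which is a contradiction.

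So any two reductions of rank $1$ share a factor, and hence all of them share the same factor. The corresponding real matrices span $V$. They cannot all have the same set $T$, since then $k(V)=2$. So they all have the same pair of colours $\{z,z'\}$, and
$$V=\{f\otimes(\vv_z-\vv_{z'}):f\in V'\}$$
for a three-dimensional space $V'\subset\R^5$ of vectors with first coordinate zero. Every non-constant pattern in $V$ then takes just the values $z$ and $z'$.

The indicator vectors of the sets $\omega^{-1}(z)$, together with the two constant vectors, give $H(V)+1\ge15$ points of $\{0,1\}^5$ in the hyperplane $V'+\R\one$. The coefficients in the equation of this hyperplane sum to zero. Since $k(V)=5$, at least three of them are nonzero. By the Erd\H os--Littlewood--Offord bound \cite{E}, a linear equation with at least three nonzero coefficients holds on at most $3/8$ of the cube, that is, at no more than $12$ points. This contradiction shows that $H(V)\le13$.
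\end{proof}

\begin{thebibliography}{99}

\bibitem{BT1} R. de la Bret\`eche and G. Tenenbaum, \emph{Two upper bounds for the Erd\H os--Hooley Delta-function}, Sci. China Math. 66 (2023), 2683--2692.

\bibitem{BT2} R. de la Bret\`eche and G. Tenenbaum, \emph{Note on the mean value of the Erd\H os--Hooley Delta-function}, Acta Arith. 219 (2025), 379--394.

\bibitem{E} P. Erd\H os, \emph{On a lemma of Littlewood and Offord}, Bull. Amer. Math. Soc. 51 (1945), 898--902.

\bibitem{FGK} K. Ford, B. Green and D. Koukoulopoulos, \emph{Equal sums in random sets and the concentration of divisors}, Invent. Math. 232 (2023), 1027--1160.

\bibitem{FKT} K. Ford, D. Koukoulopoulos and T. Tao, \emph{A lower bound on the mean value of the Erd\H os--Hooley Delta function}, Proc. London Math. Soc. 129 (2024); arXiv:2308.11987.

\bibitem{HT2} R. R. Hall and G. Tenenbaum, \emph{The average orders of Hooley's $\Delta_r$-functions, II}, Compositio Math. 60 (1986), 163--186.

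\bibitem{HT} R. R. Hall and G. Tenenbaum, \emph{Divisors}, Cambridge Tracts in Mathematics 90, Cambridge University Press, 1988.

\bibitem{H} C. Hooley, \emph{On a new technique and its applications to the theory of numbers}, Proc. London Math. Soc. 38 (1979), 115--151.

\bibitem{K} D. Koukoulopoulos, \emph{Localized factorizations of integers}, Proc. London Math. Soc. 101 (2010), 392--426.

\bibitem{KT} D. Koukoulopoulos and T. Tao, \emph{An upper bound on the mean value of the Erd\H os--Hooley Delta function}, Proc. London Math. Soc. 127 (2023), 1865--1885.

\bibitem{LP} G. Last and M. Penrose, \emph{Lectures on the Poisson process}, Cambridge University Press, 2018.

\bibitem{NT} M. Nair and G. Tenenbaum, \emph{Short sums of certain arithmetic functions}, Acta Math. 180 (1998), 119--144.

\bibitem{SS} P. Shmerkin and B. Solomyak, \emph{Absolute continuity of self-similar measures, their projections and convolutions}, Trans. Amer. Math. Soc. 368 (2016), 5125--5151.

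\end{thebibliography}

\end{document}
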